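\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\G{\mathcal{G}}
\def\U{\mathcal{U}}
\def\K{\mathcal{K}}
\def\V{\mathcal{V}}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Orthonormal generators for shift-invariant spaces]{Compactly supported orthonormal generators for shift-invariant spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
R\o ysland proved that a shift-invariant subspace of $L^2(\R^n)$ with compactly supported dual frame generators has compactly supported bi-orthogonal generators. We show that orthonormal ones exist when $n\le2$, and need not exist when $n\ge5$. The obstruction lies in an explicit finite $2$-group, and it is the only one when the rank is large. If we may pass to a sublattice of $\Z^n$, then orthonormal generators always exist precisely when $n\notin\{5,7,9,\dots\}$. We also show that the unitary extension problem for Laurent polynomials has a positive answer in two variables and a negative answer in six, and we apply this to wavelets.
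\end{abstract}

\maketitle

\section{Introduction.}
Let $\K\subset L^2(\R^n)$ be a closed subspace that is invariant under the translations $\nu_g\zeta=\zeta(\cdot-g)$, $g\in\Z^n$. For computations one would like $\K$ to have \textit{local orthonormal generators}, i.e. finitely many compactly supported functions whose translates form an orthonormal basis. Frames are easier to find. We call $\K$ \textit{local} if it contains two finite families of compactly supported functions whose translates form dual frames for $\K$. R\o ysland \cite[Theorem 4.2]{Roysland} deduced from Swan's theorem \cite{Swan} that a local space has compactly supported bi-orthogonal generators. Their number $r$ is the \textit{rank} of $\K$. We ask whether they can be chosen orthonormal.

The answer is known to be yes when $n=1$, see Hardin, Hogan and Sun \cite{HHS}, and when $r=1$, see for instance \cite{LLG}. In lattice models the same question asks whether a finite range projection has an orthonormal basis of compactly supported Wannier functions. Sathe, Harper and Roy \cite{SHR} settle dimension one and nearest neighbour projections, and leave the general case open. The topological triviality results of Read \cite{Read} show that Chern classes cannot provide a counterexample.

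A special case is the \textit{unitary extension problem}: is every unit vector of Laurent polynomials a column of a unitary matrix of Laurent polynomials? This is the step from a compactly supported orthonormal scaling function to compactly supported orthonormal wavelets. It is solved in one variable, see \cite{LLS}. To our knowledge it has been open in several variables, see Park \cite{Park}. The construction proposed by Lai \cite{Lai} uses more functions than an orthonormal basis of the wavelet space has generators, so it concerns a different question.

Our main result is Theorem \ref{main}. Every local space in $L^2(\R^2)$ has local orthonormal generators. For general $n$ there is an obstruction
$$
\kappa(\K)\in Q_n\cong\bigoplus_{k\ge5,\ k\text{ odd}}\big(\Z/2^{(k-3)/2}\big)^{\binom nk}.
$$
Every value occurs, so the answer is no for all $n\ge5$. There is no further obstruction when
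$$
r\ge r_n:=(2n+3)(3^n+1).
$$
We also determine, for every $n$ and $r$, when orthonormal generators exist for some sublattice of $\Z^n$. Finally, unitary extension is always possible if $n\le2$ or the vector has length greater than $r_n$, but it fails for every $n\ge6$.

We do not settle the question for the full lattice when $n\in\{3,4\}$ and $2\le r<r_n$, nor the extension problem for short vectors when $3\le n\le5$. All functions are complex valued.

The two-variable proof removes poles by unitary factors, as in the method of Janashia and Lagvilava \cite{JL}, and is modelled on strong approximation for algebraic groups. The obstruction rests on Dritschel's factorization theorem and Ranicki's splitting theorem. The powers of $2$ are those familiar from the signature operator, see \cite{RW}, and cutting a module along a half-space is a standard device in $L$-theory.

\section{Frames, modules and hermitian forms.}

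\subsection{Forms.}
Let $\A=\A_n=\C[z_1^{\pm1},\dots,z_n^{\pm1}]$, with the involution $*$ given by complex conjugation on $\T^n$. We write $z_j=e^{i\theta_j}$. Inequalities between hermitian matrices are meant at every point of $\T^n$.

A \textit{form} is a finitely generated free $\A$-module $V$ with a hermitian pairing $[\cdot,\cdot]$, linear in the second variable, whose Gram matrix is invertible over $\A$. A submodule that is itself a form is an orthogonal summand. Conversely, an orthogonal summand is a form, since finitely generated projective $\A$-modules are free \cite{Swan}. We let $I_{p,q}$ denote the form $\diag(1_p,-1_q)$ and put $I_p=I_{p,0}$. If $V$ has rank $k$, then $V\oplus-V\cong I_{k,k}$.

A form $E$ is \textit{positive} if its Gram matrix is $>0$, \textit{standard} if it is isometric to some $I_r$, and \textit{stably standard} if some $E\oplus I_k$ is standard. A vector $u\in I_m$ with $[u,u]=1$ is \textit{extendable} if it is a column of a unitary matrix over $\A$, i.e. if $u^\perp$ is standard. If all unit vectors of length greater than $r$ are extendable, then stably standard forms of rank at least $r$ are standard, since we may cancel one $I_1$ at a time.

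For tuples of vectors, $[\xi,\eta]$ denotes the matrix of pairings.

\begin{lemma}\label{reflection}
Suppose that $[\xi,\xi]=[\eta,\eta]=\epsilon1$ and $[\xi,\eta]=c1$, with real constants $c\ne\epsilon$. Then an isometry takes $\xi$ to $\eta$.
\end{lemma}
\begin{proof}
Put $\delta=\xi-\eta$ and use the reflection $v\mapsto v-\delta[\delta,v]/(\epsilon-c)$.
\end{proof}

\subsection{Three known results.}\ 

\textbf{(D)} A hermitian matrix over $\A$ that is $>0$ equals $b^*b$ for a rectangular matrix $b$ over $\A$. This is due to Dritschel \cite{Dritschel}.

\textbf{(K)} The topological $K$-theory $K^0(\T^n)\oplus K^{-1}(\T^n)$ is the exterior algebra on the classes $x_j=[z_j]\in K^{-1}$. We write $x_S=\prod_{j\in S}x_j$. The group $K^{-1}$ consists of the stable homotopy classes $[a]$ of continuous invertible matrices. If $N$ is a vector bundle, then its automorphism $z_j$ has class $[N]x_j$. If $a$ is a $q\times q$ matrix that is invertible on $\T^n$ and polynomial in $z_n$, then its cokernels on the Hardy space $H^2(\C^q)$ in the variable $z_n$ form a bundle $C$ over $\T^{n-1}$, and $[a]=[a|_{z_n=1}]\pm[C]x_n$. See \cite{Atiyah}.

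\textbf{(R)} Let $W(\A_n)$ be the Witt ring, in which forms are identified when they become isometric after adding forms $I_{k,k}$. There is a $\beta\in W(\A_2)$ such that $W(\A_n)$ is the free abelian group on the products
$$
\beta_S=\beta(z_{j_1},z_{j_2})\cdots\beta(z_{j_{2m-1}},z_{j_{2m}}),\qquad S=\{j_1<\dots<j_{2m}\},\quad m\ge0.
$$
This is the $n$-fold iteration of Ranicki's splitting $L^k(R[z^{\pm1}])=L^k(R)\oplus\sigma L^{k-1}(R)$, where $\sigma$ is the symmetric signature of the circle, see \cite{Ranicki} and \cite{MR}. The splitting has this form because the rings involved contain $\frac12$ and have trivial reduced $K_0$. One starts from $L^k(\C)$, which is $\Z$ for even $k$ and $0$ for odd $k$.

\subsection{The module of compactly supported vectors.}
Let $\K$ be local and let $E$ consist of its compactly supported elements. We let $z^g$ act as $\nu_g$ and put $[\zeta,\eta]=\sum_g\langle\eta,\nu_g\zeta\rangle z^g$. For a subgroup $\Gamma\subset\Z^n$ of finite index, $E_\Gamma$ denotes $E$ as a module over $\C[\Gamma]\cong\A_n$, with only the terms $g\in\Gamma$ kept in the pairing. We use the same notation for any form.

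\begin{lemma}\label{dictionary}
The module $E$ is a positive form, and $\K$ has local orthonormal generators for $\Gamma$ if and only if $E_\Gamma$ is standard. Every positive form comes from a space that has a Parseval frame with finitely many generators in $C_c^\infty(\R^n)$.
\end{lemma}
\begin{proof}
The expansion of a compactly supported vector in a frame of compactly supported translates is finite. Hence the bi-orthogonal generators $\eta,\tilde\eta$ of \cite[Theorem 4.2]{Roysland} are dual bases of $E$, and the positive semidefinite matrix $[\eta,\eta]$ has the inverse $[\tilde\eta,\tilde\eta]$. Likewise, local orthonormal generators for $\Gamma$ form an orthonormal basis of $E_\Gamma$. The converse holds since $E$ is dense in $\K$.

By (D), any positive form $E$ is an orthogonal summand of some $I_m$. Realize the basis of $I_m$ by smooth unit vectors with disjoint supports in $(0,1)^n$. Their projections to $E$ generate a Parseval frame for $\overline E$, and the frame expansion shows that $E$ contains every compactly supported element of $\overline E$.
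\end{proof}

\section{Positive forms in two variables.}

\begin{theorem}\label{two}
Every positive form over $\A_2$ is standard. In particular, every unit vector over $\A_2$ is extendable.
\end{theorem}
\begin{proof}
Call the variables $z,w$ and let $G$ be an $r\times r$ Gram matrix. Its determinant is a positive unit of $\A_2$, hence a constant. We may assume that $\det G=1$ and $r\ge2$. Let $K=\C(z)$ and $\G=SL_r(K[w^{\pm1}])$.

First we find $F\in\G$ with $G=F^*F$. Take a Birkhoff factorization
$$
G=G_-\diag(w^{k_1},\dots,w^{k_r})G_+,\qquad G_+\in GL_r(K[w]),\quad G_-\in GL_r(K[w^{-1}]).
$$
Here $\sum k_i=0$. If $k_i<0$ and $x=G_+^{-1}e_i$, then $x^*Gx$ is hermitian and lies in $w^{-1}K[w^{-1}]$. It is therefore zero, contrary to positivity. So all $k_i$ vanish. Now $C=(G_+^{-1})^*GG_+^{-1}=(G_+^{-1})^*G_-$ is hermitian with entries in $K[w^{-1}]$, and so has entries in $K$. The Gram--Schmidt process and the scalar Fej\'er--Riesz lemma give $C=C_1^*C_1$ with $C_1\in GL_r(K)$. The determinant of $C_1G_+$ has modulus one, and dividing the first row by it gives $F$.

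Next we remove the poles of $F$. Let $R\subset K$ be the ring of functions without poles in $\Delta=\{0<|z|<1\}$. For a polynomial $f(z)$ with all its zeros in $\Delta$, put
$$
\G(f)=\{g\in SL_r(R[w^{\pm1}]) : g\equiv1\bmod f\}.
$$
By clearing denominators we see that a given element of $GL_r(K[w^{\pm1}])$ conjugates some $\G(f')$ into $\G(f)$. So the $\G(f)$ are basic neighbourhoods of $1$ for a group topology on $\G$, and these conjugations are continuous. Let $\U=\{U\in\G:U^*U=1\}$. Its closure $\overline\U$ is a subgroup that is normalized by all unitary matrices over $K[w^{\pm1}]$. We claim that $\overline\U=\G$.

Let $E_{ij}$ denote the matrix units. For $i\ne j$, $c\in\C$ and $k\in\Z$, the matrix
\begin{equation}\label{X}
X=cz^kE_{ij}-\bar cz^{-k}E_{ji}
\end{equation}
is conjugate to a constant matrix by a diagonal matrix of monomials. So $\exp(tX)\in\U\cap SL_r(\A_1)$ for real $t$. The real span of these $X$ contains $hE_{ij}-h^*E_{ji}$ for all $h\in\A_1$. Since $f$ and $f^*$ are coprime, we may prescribe $h$ modulo $f$ and have $h^*\equiv0$. Thus the reductions of the $X$ generate the Lie algebra of $SL_r(\A_1/f)=SL_r(R/f)$. This is a connected Lie group of finite dimension, so it is generated by the reductions of the $\exp(tX)$. As $f$ was arbitrary, $SL_r(R)\subset\overline\U$.

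Given $a\in K$, choose a finite Blaschke product $B$ with $Ba\in R$. Then $1+aw^kE_{ij}$ is conjugate to $1+BaE_{ij}\in\overline\U$ by the unitary diagonal matrix with $B^{-1}w^k$ in position $i$ and ones elsewhere. These elementary matrices generate $\G$, since $K[w^{\pm1}]$ is Euclidean. The claim follows.

In particular $F\in\U\G(1)$, so we may assume that $F\in SL_r(R[w^{\pm1}])$. Then $F$ and $F^{-1}$ have no poles in $\Delta$, and $F=(F^{-1})^*G$ has none in $1<|z|<\infty$. There are none on the circle, because $F^*F=G$ is bounded on $\T^2$. Hence $F\in SL_r(\A_2)$.
\end{proof}

\section{The stable classification of positive forms.}

\subsection{Signatures.}
The positive and negative eigenspaces of the Gram matrix of a form $V$ define bundles $V_\pm$ over $\T^n$ whose sum is trivial. The formula $\sig V=[V_+]-[V_-]$ gives a ring homomorphism $W(\A_n)\to K^0(\T^n)$.

For an invertible matrix $U$ and an additional angle $\theta$, put $c(U)=\frac12(1+\cos\theta)+\frac12(1-\cos\theta)U$ and
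$$
\Phi(U)=\begin{pmatrix}\sin\theta&c(U^{-1})\\ c(U)&\frac14\sin\theta\,(U+U^{-1}-2)\end{pmatrix}.
$$
The four blocks commute, and their $2\times2$ determinant is $-1$.

\begin{lemma}\label{clutch}
If $U$ is a continuous unitary $k\times k$ matrix on a torus, then the negative eigenbundle of $\Phi(U)$ has class $k\pm[U]x$. Here $x=[e^{i\theta}]$, and the sign does not depend on $U$.
\end{lemma}
\begin{proof}
Where $\sin\theta\ge0$ the upper left block is $\ge0$, so the negative bundle projects isomorphically onto the second summand. Where $\sin\theta\le0$ the lower right block is $\ge0$, so it projects isomorphically onto the first. The negative eigenvectors are $(v,-v)$ at $\theta=0$ and $(v,-Uv)$ at $\theta=\pi$. Thus $U$ is a clutching function.
\end{proof}

In particular, with $\theta=\theta_1$, the form $H=\Phi(z_2)$ over $\A_2$ has $[H_-]=1\pm x_1x_2$.

\begin{proposition}\label{signature}
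A positive form of rank $r$ is Witt equivalent to $I_r$. If $|S|=2m>0$, then the coefficient of $x_S$ in $[V_-]$ is divisible by $2^{m-1}$ for every form $V$, and some $V$ has $[V_-]\in\Z+2^{m-1}x_S$.
\end{proposition}
\begin{proof}
We have $\sig V=\operatorname{rank}V-2[V_-]$. Subtracting an integer from $\beta$ changes the basis in (R) triangularly, so we may assume that $\sig\beta=2kx_1x_2$ with $k\in\Z$. The form $H$ shows that $k=\pm1$. Hence $\sig\beta_S=\pm2^mx_S$, and $\sig$ is injective. All the assertions follow.
\end{proof}

\subsection{Isometries of indefinite forms.}
A \textit{negative tuple} in $I_{p,q}$ is a continuous $(p+q)\times q$ matrix $\xi$ on $\T^n$ with $[\xi,\xi]<0$. We write $\xi=(b,a)$, where $a$ is the lower $q\times q$ block. Then $a$ is invertible, and we define
$$
\cl(\xi)=[a]\in K^{-1}(\T^n).
$$
Let $e=(0,1)$. For an isometry $U$ of $I_{p,q}$ over $\A$, put $d(U)=\cl(Ue)$. The path $(tb,a)$ joins $\xi$ to $ea$ through negative tuples, so
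\begin{equation}\label{add}
\cl(U\xi)=d(U)+\cl(\xi).
\end{equation}
As $p$, $q$ and $U$ vary, the classes $d(U)$ form a subgroup $D_n$. For odd $k$, let $m_k=\max(1,2^{(k-3)/2})$.

\begin{proposition}\label{D}
We have $D_n=\bigoplus_{|S|\text{ odd}}m_{|S|}\Z x_S$.
\end{proposition}
\begin{proof}
Suppose that $U$ preserves a maximal negative subbundle $N$. This bundle is spanned by a negative tuple $(b,1)$, so \eqref{add} gives $d(U)=[U|_N]$. Apply this to $U=z_j\oplus1$ on $V\oplus-V\cong I_{k,k}$, with $N=V_-\oplus V_+$. We get $[V_-]x_j\in D_n$ for every form $V$. Proposition \ref{signature} now gives the inclusion $\supset$.

For the other inclusion we must show that $m_{|S|}$ divides the coefficient of $x_S$ in $d(U)$. Setting the other variables equal to $1$, we may assume that $|S|=n\ge3$. Write $w=z_n$ and $\B=\A_{n-1}$. We multiply $U$ by a power of $w$ to make it polynomial in $w$, say of degree $l$. This changes $d(U)$ only by a multiple of $x_n$.

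Give $I_{p,q}$ the $\B$-valued pairing obtained by taking the constant term in $w$. Then $L=\B[w]^{p+q}$ is an orthogonal summand, and so is $UL\subset L$. Hence
$$
L=UL\oplus V,\qquad V=L\cap U(L^\perp).
$$
The module $V$ consists of polynomials of degree less than $l$, and is an orthogonal summand of the form consisting of all such polynomials. So $V$ is a form over $\B$.

Evaluate at $y\in\T^{n-1}$ and complete. We get $H^2(\C^{p+q})=U_yH^2(\C^{p+q})\oplus V_y$, orthogonally for the indefinite pairing. The closed subspace
$$
\mathcal N=U_y\big(0\oplus H^2(\C^q)\big)\oplus V_{-,y}
$$
is negative, and its orthogonal complement $U_y(H^2(\C^p)\oplus0)\oplus V_{+,y}$ is positive. The projection $\pi:\mathcal N\to H^2(\C^q)$ is bounded below, since $\mathcal N$ is negative. It is onto, since a non-zero vector of $H^2(\C^q)$ orthogonal to $\pi\mathcal N$ would be a negative vector in that complement. If $a$ is the lower right block of $U$, then $\pi$ takes the first summand of $\mathcal N$ to $a_yH^2(\C^q)$. So $\pi$ identifies $V_-$ with the cokernel bundle of $a$. By (K), the top coefficient of $d(U)$ is that of $[V_-]$ up to sign, and Proposition \ref{signature} applies.
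\end{proof}

We define $Q_n=K^{-1}(\T^n)/D_n$. This is the group in the introduction. In particular $Q_n=0$ for $n\le4$, and $Q_5=\Z/2$.

\subsection{The obstruction.}
A negative tuple $\xi$ is \textit{normalized} if its entries lie in $\A$ and $[\xi,\xi]=-1$. Then $\xi^\perp$ is a positive form. If $\xi$ has entries in $\A$ and $[\xi,\xi]<-1$, then by (D) we can normalize it by adding a block in new positive coordinates. We call this \textit{padding}. It does not change $\cl(\xi)$.

Let $E$ be a positive form. By Proposition \ref{signature} there is a normalized $\xi$ in some $I_{p,q}$ with $\xi^\perp\cong E\oplus I_k$. We define
$$
\kappa(E)=\cl(\xi)+D_n\in Q_n.
$$
We may enlarge $I_{p,q}$ by positive coordinates, and by negative coordinates whose basis vectors are appended to $\xi$, without changing $\cl(\xi)$. In this way any two choices of $\xi$ can be placed in the same $I_{p,q}$. They then have isometric complements, so they differ by an isometry. By \eqref{add}, $\kappa(E)$ is well defined. It is additive under orthogonal sums and vanishes on standard forms.

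\begin{lemma}\label{homotopy}
If two normalized tuples in $I_{p,q}$ are homotopic through negative tuples, then an isometry of some $I_{p+l,q}$ takes one to the other.
\end{lemma}
\begin{proof}
Multiplying the homotopy $\xi_t$ by $(-[\xi_t,\xi_t])^{-1/2}$, we may assume that $[\xi_t,\xi_t]=-1$. By subdivision and approximation we find tuples $\eta_0,\dots,\eta_s$ over $\A$, starting and ending with the given ones, such that
$$
\|[\eta_i,\eta_j]+1\|<\tfrac14\quad\text{on }\T^n\text{ whenever }|i-j|\le1.
$$
For each $i$, introduce a new summand $I_q^{(i)}\cong I_q$ and consider $(2\eta_i,1)$, with the $1$ in this summand. Its Gram matrix is $<-2$. Pad it, again in new coordinates for each $i$, to a normalized tuple $\tilde\eta_i$. We have $[\tilde\eta_i,\eta_i]=-2$ for $i=0$ and $i=s$. So by Lemma \ref{reflection} it suffices to take $\tilde\eta_j$ to $\tilde\eta_{j+1}$.

Let $\chi=(\frac12\eta_j,c_j,c_{j+1})$, where $c_i=-1-[\eta_i,\eta_j]$ is placed in $I_q^{(i)}$. Then $[\chi,\tilde\eta_i]=-1$ for $i=j,j+1$, and $[\chi,\chi]<-\frac3{16}+\frac2{16}$. Pad $4\chi$ to a normalized tuple $\zeta$. Since $[\zeta,\tilde\eta_j]=[\zeta,\tilde\eta_{j+1}]=-4$, two applications of Lemma \ref{reflection} finish the proof.
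\end{proof}

\begin{theorem}\label{stable}
Every element of $Q_n$ is $\kappa(E)$ for some positive form $E$. Moreover, $\kappa(E)=0$ if and only if $E$ is stably standard.
\end{theorem}
\begin{proof}
Any class in $K^{-1}(\T^n)$ is represented by a matrix $a$ over $\A$, by approximation. Scale it so that $a^*a>1$, and pad it to a normalized $\xi$. Then $\kappa(\xi^\perp)=[a]+D_n$.

Suppose that $\kappa(E)=0$. After enlarging $I_{p,q}$ and applying an isometry, we have $\xi^\perp\cong E\oplus I_k$ with $\xi=(b,a)$ and $[a]=0$. After enlarging $q$ further, $a$ is homotopic to $1$ through invertible matrices. So $\xi$ is homotopic to $e$, and $E\oplus I_{k+l}$ is standard by Lemma \ref{homotopy}. The converse is clear.
\end{proof}

\begin{remark}
Here is an explicit example for $n=5$. Let $\gamma_1,\dots,\gamma_5$ be anticommuting hermitian $4\times4$ involutions, and take the usual lattice Dirac symbol
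$$
a=\sum_j\cos\theta_j-4+i\sum_j\gamma_j\sin\theta_j.
$$
Then $a^*a=1+\frac12\sum_{j<k}|(1-z_j)(1-z_k)|^2$. Let $b$ be the column of the ten blocks $2^{-1/2}(1-z_j)(1-z_k)1_4$. The six coefficients of $a$ define a map $\T^5\to\R^6\setminus0$ of degree $\pm1$, so $[a]=\pm x_1\cdots x_5$. Hence $(b,a)^\perp\subset I_{40,4}$ is a positive form that is not stably standard.
\end{remark}

\section{The unitary extension problem.}

\subsection{Long vectors.}

\begin{lemma}\label{one}
Let $L_0,\dots,L_s\subset I_m$, where $s=3^n$, be mutually orthogonal submodules. If each $L_i$ contains $v_i,v_i'$ with $[v_i,v_i']=1$, then their sum contains a unit vector.
\end{lemma}
\begin{proof}
Let $\|\cdot\|_1$ be the $l^1$-norm of the coefficients. Put $\alpha_i=[v_i,v_i]>0$ and $\alpha_i'=[v_i',v_i']$. Rescaling $v_i$ and $v_i'$, we may assume that $\alpha=\sum_{i\ge1}\alpha_i<1$. Let $C=\max\|\alpha_i'\|_1$. The smooth function $((1-\alpha)/\alpha_0)^{1/2}$ has an absolutely convergent Fourier series. So there is a hermitian $h\in\A$ such that $\rho=1-\alpha-h^2\alpha_0$ satisfies $\|\rho\|_1\le1/(2C)$.

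Choose $l$ so that the exponents of $\rho$ and all $\alpha_i'$ lie in $\Omega=\{-l,\dots,l\}^n$. The box $\{-3l-1,\dots,3l+1\}^n$ is a disjoint union of translates $g_i+\Omega$, $1\le i\le s$. Let $Y$ be the real space of hermitian elements with exponents in this box. Write $\psi\in Y$ as $\sum_iz^{g_i}\psi_i$, with the exponents of $\psi_i$ in $\Omega$, and put
$$
\zeta=hv_0+\sum_{i\ge1}\big(z^{-g_i}v_i+\tfrac12\psi_iv_i'\big).
$$
Then
$$
[\zeta,\zeta]=1-\rho+\psi+P(\psi),\qquad P(\psi)=\tfrac14\sum_{i\ge1}\alpha_i'\psi_i^*\psi_i.
$$
Here $P(\psi)\in Y$ and $\|P(\psi)\|_1\le\frac C4\|\psi\|_1^2$. So $\psi\mapsto\rho-P(\psi)$ preserves the closed ball of radius $1/C$ in $Y$. By Brouwer's theorem it has a fixed point, and there $[\zeta,\zeta]=1$.
\end{proof}

\begin{theorem}\label{long}
Every unit vector $u\in I_m$ with $m>r_n$ is extendable. Hence a stably standard form of rank at least $r_n$ is standard.
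\end{theorem}
\begin{proof}
Divide the first $r_n$ coordinates into $3^n+1$ groups, each made of a single coordinate and two blocks of $n+1$ coordinates. The vector $u$ has no zeros on $(\C^\times)^n$. By a dimension count, $n+1$ generic linear combinations of its entries have no common zero there, and so generate the unit ideal. The unitary group is Zariski dense in $GL_m(\C)$. After applying a constant unitary matrix, we may therefore assume that each block supports a vector whose pairing with $u$ is $1$.

In a given group, let $y$ and $y'$ be these vectors for the two blocks, and let $e_k$ be the basis vector of the single coordinate. Then $v=e_k-[u,e_k]y$ and $v'=e_k-[u,e_k]y'$ are orthogonal to $u$, and $[v,v']=1$. Lemma \ref{one} gives a unit vector $\zeta$ that is orthogonal to both $u$ and $e_m$. By Lemma \ref{reflection}, there are isometries that take $e_m$ to $\zeta$ and $\zeta$ to $u$.
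\end{proof}

\subsection{A counterexample in six variables.}
A \textit{quaternionic structure} on a form is an additive map $j$ with
$$
j(fv)=f^*jv,\qquad j^2=-1,\qquad[jv,jv']=[v',v].
$$
These relations imply that $[v,jv]=0$. On $\A^2$ we use $j(f_1,f_2)=(-f_2^*,f_1^*)$, and on $\A^{2k}$ its direct sums.

\begin{lemma}\label{quat}
There is a positive form $E$ over $\A_5$ that has a quaternionic structure and satisfies $\kappa(E)\ne0$.
\end{lemma}
\begin{proof}
First we construct an isometry over $\A_3$. Write the matrix $H$ following Lemma \ref{clutch} as $t+h$, with $t$ scalar and $h$ traceless. Since $\det H=-1$, we have $h^2=1+t^2$. The operator
$$
J=\begin{pmatrix}ih&t\\t&-ih\end{pmatrix}
$$
on $I_{2,2}$ is skew-adjoint, commutes with $j$ and satisfies $J^2=-1$. Define $J_0$ in the same way from $t=0$ and $h=\diag(1,-1)$. Then
$$
U=\big(\cos\tfrac{\theta_3}2+J\sin\tfrac{\theta_3}2\big)\big(\cos\tfrac{\theta_3}2-J_0\sin\tfrac{\theta_3}2\big)
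$$
is an isometry over $\A_3$ that commutes with $j$. Shrink $t$ to $0$ while rescaling $h$ to keep $h^2=1+t^2$. This deforms $U$ through continuous isometries to $U_+\oplus U_-$, where
$$
U_\pm=(z_3^{\pm1}P+1-P)(z_3^{\pm1}P_0+1-P_0)^{-1}.
$$
Here $P$ is the projection onto $H_+$ and $P_0=\diag(1,0)$. So $[U_+]=-[U_-]=\pm x_1x_2x_3$.

Next take $\theta=\theta_4$, and let $V$ be the module $I_{2,2}\oplus I_{2,2}$ over $\A_4$ with the new pairing $[v,\Phi(U)v']$. This is a form of rank $8$, its Gram matrix commutes with $j$, and it deforms to $\Phi(U_+)\oplus-\Phi(U_-)$. By Lemma \ref{clutch},
$$
[V_-]=4\pm2x_1x_2x_3x_4.
$$
Quaternionic bundles over $\T^4$ are classified by their rank and second Chern number, and all Chern numbers occur in quaternionic rank one. Thus $V_-\cong\gamma\oplus\gamma$ as quaternionic bundles, where $[\gamma]=2\pm x_1x_2x_3x_4$.

Now work over $\A_5$, and give $V\oplus-V$ the quaternionic structure $\tilde j=z_5j\oplus j$. The maximal negative bundle $V_-\oplus V_+$ is trivial as a quaternionic bundle for $j\oplus j$. So it has a continuous basis $\eta^0$, independent of $z_5$, that consists of pairs $v,(j\oplus j)v$. Let $g$ be the identity on $V_+$. On $V_-=\gamma\oplus\gamma$, let $g$ be $e^{i\theta_5/2}$ times the real rotation by $\theta_5/2$. Then $g$ is single valued, $g(j\oplus j)=\tilde jg$, and $[g]=[\gamma]x_5$. Hence $\eta=g\eta^0$ consists of pairs $v,\tilde jv$. Identify $V\oplus-V$ with $I_{8,8}$ by an isometry over $\A_4$. Then $\cl(\eta)=\cl(\eta^0)+[\gamma]x_5$ has an odd top coefficient.

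By approximation and scaling we may assume that $\eta$ has entries in $\A_5$, still consists of such pairs, and satisfies $[\eta,\eta]<-1$. As a map from $\A_5^8$ it intertwines $j$ and $\tilde j$. Write $-1-[\eta,\eta]=b^*b$ by (D), and put $b'v=2^{-1/2}(bv,\overline{bjv})$, where the bar applies $*$ to each entry. Then $b'$ is linear, $b'^*b'=b^*b$, and $b'$ intertwines $j$ with the quaternionic structure $(v,v')\mapsto(\bar v',-\bar v)$. So padding $\eta$ with $b'$ gives a normalized tuple $\xi$ with invariant span. We take $E=\xi^\perp$.
\end{proof}

\begin{theorem}\label{six}
For every $n\ge6$ there is a unit vector over $\A_n$ that is not extendable.
\end{theorem}
\begin{proof}
It suffices to treat $n=6$, since further variables can be set equal to $1$. Assume that all unit vectors are extendable, so that all stably standard forms over $\A_6$ are standard. Let $\B=\A_5$ and $w=z_6$. With $E$ as in Lemma \ref{quat}, put
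$$
M=E[w^{\pm1}]\oplus E[w^{\pm1}],\qquad\hat j=j\oplus wj.
$$
Since $Q_5=\Z/2$, the form $M$ is stably standard, and so contains a unit vector $v_1$. The complement of the orthonormal pair $v_1,\hat jv_1$ is again $\hat j$-invariant and stably standard. By induction, $M$ has an orthonormal basis $v_1,\hat jv_1,\dots,v_s,\hat jv_s$.

Give $M$ the $\B$-valued pairing obtained by taking the constant term in $w$. Let $L'$ be the $\B[w]$-span of the $v_i$ and the $w\hat jv_i$. Then $M=L'\oplus\hat jL'$ orthogonally. For large $k$, the orthogonal summand $L=w^{k+1}(E[w]\oplus E[w])$ of $M$ lies in $L'$, so $L'=L\oplus N$ orthogonally for some $N$.

We compute the complement of $L\oplus\hat jL$ in two ways. On the one hand it is $N\oplus\hat jN$. On the other hand it consists of the degrees $-k,\dots,k$ in the first summand of $M$ and the degrees $1-k,\dots,k$ in the second. Hence
$$
N\oplus\hat jN\cong E^{\oplus(4k+1)}.
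$$
So $N$ and $\hat jN$ are positive forms over $\B$. They are conjugate, so one is stably standard if and only if the other is. By Theorem \ref{stable} they have the same obstruction in $\Z/2$. This gives $\kappa(E)=0$, a contradiction.
\end{proof}

\section{Shift-invariant subspaces in $L^2(\R^n)$.}
For a local space $\K$ with module $E$ we put $\kappa(\K)=\kappa(E)$. When $n$ is odd, we let $\kappa_{\rm top}(\K)\in\Z/m_n$ be the coefficient of $x_1\cdots x_n$ in $\kappa(\K)$. When $n$ is even, we put $\kappa_{\rm top}(\K)=0$.

\begin{theorem}\label{main}
Let $\K\subset L^2(\R^n)$ be a non-zero local space of rank $r$.
\begin{enumerate}
\item If $n\le2$, then $\K$ has local orthonormal generators.
\item If $\K$ has local orthonormal generators, then $\kappa(\K)=0$. The converse holds when $r\ge r_n$.
\item If $n\le4$, then $\K$ has local orthonormal generators for every subgroup $\Gamma\subset\Z^n$ of finite index at least $r_n/r$.
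\item The space $\K$ has local orthonormal generators for some subgroup of finite index if and only if $\kappa_{\rm top}(\K)=0$.
\item Every element of $Q_n$ is the obstruction of a local space that has a Parseval frame with finitely many generators in $C_c^\infty(\R^n)$.
\end{enumerate}
In particular, for every $n\ge5$ some local space has no local orthonormal generators. Every local space has them for some sublattice if and only if $n\notin\{5,7,9,\dots\}$.
\end{theorem}
\begin{proof}
We use Lemma \ref{dictionary} throughout. Part (1) is Theorem \ref{two}, where we set $z_2=1$ if $n=1$. Parts (2) and (5) follow from Theorems \ref{stable} and \ref{long}. So does (3), because $Q_n=0$ and $E_\Gamma$ has rank $r[\Z^n:\Gamma]$.

For (4), let $\xi=(b,a)$ be a normalized tuple with $\xi^\perp\cong E\oplus I_k$. The tuples $z^g\xi$, with $g$ running through coset representatives for $\Gamma$, together play the same role for $E_\Gamma$. So $\kappa(E_\Gamma)$ is represented by $\pi_*[a]$, where the homomorphism $\pi_*$ replaces a matrix over $\A$ by the matrix of the same operator over $\C[\Gamma]$.

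Let $\pi^*:\bigwedge\Gamma\to\bigwedge\Z^n$ be the map on $K$-theory induced by the inclusion. A matrix with entries in $\C[\Gamma]$ is replaced by $[\Z^n:\Gamma]$ copies of itself, so $\pi_*\pi^*=[\Z^n:\Gamma]$. Since $\pi^*$ is a rational isomorphism, $\pi_*$ preserves the exterior degree and is $\pm1$ in the top degree. Hence $\kappa(E_\Gamma)\ne0$ for every $\Gamma$ if $\kappa_{\rm top}(\K)\ne0$.

For $\Gamma=N\Z^n$ the same relation gives $\pi_*x_S=N^{n-|S|}x_S$. If $\kappa_{\rm top}(\K)=0$ and $N$ is a large power of $2$, then $\kappa(E_\Gamma)=0$ and $rN^n\ge r_n$. So $E_\Gamma$ is standard.
\end{proof}

\section{Two applications to multiresolution analysis.}
Let $A$ be an integer matrix whose eigenvalues have modulus greater than $1$. Put $m=|\det A|$ and $T\zeta=\sqrt m\,\zeta(A\,\cdot)$. We consider multiresolution analyses, MRAs, in the sense of \cite[Definition 5.1]{Roysland}, with a local scaling space $\V\subset T\V$. If $E$ is the module of $\V$, then $T\V$ is local with module $TE$, and $E$ is an orthogonal summand of $TE$. Its complement is the module of the wavelet space $T\V\ominus\V$, which is therefore local.

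\subsection{Existence of orthonormal wavelets.}
The next result strengthens the bi-orthogonal conclusion of \cite[Theorem 5.2]{Roysland}.

\begin{theorem}
If $n\le2$, then the scaling space and the wavelet space both have local orthonormal generators. For any $n$, the wavelet space has them if $\V$ has $r$ local orthonormal generators and $r(m-1)\ge r_n$.
\end{theorem}
\begin{proof}
The first claim follows from Theorem \ref{main}. In the second, $E\cong I_r$ and $TE\cong I_{rm}$. So the complement is stably standard of rank $r(m-1)$, and Theorem \ref{long} applies.
\end{proof}

\subsection{Scaling functions without compactly supported wavelets.}

\begin{theorem}
For every $n\ge6$ there are a dilation $A$ and an MRA with a single compactly supported orthonormal scaling function, whose wavelet space has no local orthonormal generators.
\end{theorem}
\begin{proof}
Let $u=(u_0,\dots,u_{m-1})$ be a unit vector that is not extendable. Then $m\ge3$, since $(u_0,u_1)$ is extended by $(-u_1^*,u_0^*)$. We first move $u$ close to the constant vector $u^0=m^{-1/2}(1,\dots,1)$.

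Since $u^\perp$ is free, $u$ is a column of a matrix in $SL_m(\A)$. By Suslin \cite{Suslin}, this group is generated by elementary matrices when $m\ge3$. So $u:\T^n\to S^{2m-1}$ is null-homotopic. Lifting the homotopy, we find $W$ in the identity component of $C(\T^n,SU(m))$ with $Wu=u^0$. The matrices \eqref{X}, now with arbitrary monomials, generate a dense Lie subalgebra of $C(\T^n,\mathfrak{su}(m))$. Trotter's formulas then show that $W$ is a uniform limit of unitary matrices over $\A$, as in \cite[\S3.5]{PS}. Applying one of these and then a constant unitary matrix, we may assume that $|u-u^0|<\frac12$ on $\T^n$ and that $u(1,\dots,1)=u^0$.

Let $A(t_1,\dots,t_n)=(t_2,\dots,t_n,mt_1)$, so that $A^n=m1$, and put
$$
\mu(\omega)=m^{-1/2}\sum_{l=0}^{m-1}e^{-il\omega_n}u_l(e^{-iA^{t}\omega}).
$$
Then $\mu(0)=1$, and $[u,u]=1$ is the quadrature mirror condition for $\mu$. Let $\Omega=[-\pi,\pi]^n$. All the sets $(A^t)^{-k}\Omega$ with $k\ge1$ lie in the strip $|\omega_n|\le\pi/m$, where
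$$
|\mu(\omega)|\ge\Big|\frac1m\sum_le^{-il\omega_n}\Big|-\frac12\ge\frac2\pi-\frac12>0.
$$
This is Cohen's criterion, see \cite{LW}. So $\mu$ is the mask of a compactly supported orthonormal scaling function $\phi$ of an MRA. The functions $T\nu_{le_n}\phi$, $0\le l<m$, form an orthonormal basis of $TE$, in which $\phi$ has the coordinates $u$. The module of the wavelet space is therefore $u^\perp$, which is not standard.
\end{proof}

\end{document}
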